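# Central limit theorem for driven lattice gases in three and more dimensions: the relaxed sector condition without duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in $d\ge3$ the equilibrium density fluctuations of an asymmetric zero-range process converge to the solution of the linear stochastic heat equation, under diffusive scaling in the frame moving with the characteristic velocity. The bulk diffusivity has a finite, positive limit. The same holds for elliptic finite-range exclusion processes with speed change which leave a Bernoulli measure invariant. The proof carries over to particle systems a truncation argument of Tóth for random walks in divergence-free environments. It needs no duality, no attractiveness, no spectral gap for the conservative dynamics, and no smallness of the drift.

## 1 Introduction

Van Beijeren, Kutner and Spohn [BKS] predicted that a driven system with one conservation law is diffusive in $d\ge3$. For the asymmetric *simple* exclusion process this was established in [EMY, LY, CLO]. Those proofs expand functions in Walsh polynomials and rest on two special facts:

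- The symmetric part $S$ of the generator preserves the degree (duality).
- The pieces of the antisymmetric part $A$ which change the degree $n$ are bounded by $C\sqrt n$ relative to $S$.

Duality fails for the zero-range process with a general nonlinear rate, and for exclusion with general speed change. Here we prove the prediction for both classes. We know of no earlier proof for either.

Our starting point is Tóth's paper [T]. There, skew-self-adjointness of $S^{-1/2}AS^{-1/2}$ is obtained by writing its adjoint as a weak limit of bounded, skew-self-adjoint truncations, and the corrector is then found by inverting one operator. This scheme does not require $S$ to commute with the truncation, which is the freedom we need.

### 1.1 Preliminaries

Fix $d\ge3$. Configurations are $\eta\in E^{\mathbb Z^d}$, with $E=\{0,1,2,\dots\}$ or $E=\{0,1\}$. We write $\eta^{x,y}$ for the result of moving a particle from $x$ to $y$. The shifts act on functions, with $\tau_x\eta_y=\eta_{x+y}$. The generator is
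$$Lf(\eta)=\sum_{x,z}r_{x,z}(\eta)\big(f(\eta^{x,x+z})-f(\eta)\big),\qquad r_{x,z}=\tau_xr_{0,z},$$
where finitely many $z\ne0$ occur.

The process $\eta(t)$ starts from a stationary product measure $\mu=\nu^{\otimes\mathbb Z^d}$, and $\mathbf E$ is its expectation. The mean, scalar product and norm in the real space $L^2(\mu)$ are $\langle f\rangle$, $\langle f,h\rangle$ and $\|f\|$. Put
$$\rho=\langle\eta_0\rangle,\qquad u_x=\eta_x-\rho,\qquad \chi=\|u_0\|^2 .$$

Let $\mathcal C$ be the space of local functions of at most polynomial growth, and let
$$\langle\!\langle f,h\rangle\!\rangle=\sum_x\big(\langle\tau_xf,h\rangle-\langle f\rangle\langle h\rangle\big),\qquad \mathcal C_0=\{f\in\mathcal C:\langle f\rangle=\langle\!\langle f,u_0\rangle\!\rangle=0\}.$$
The current, the characteristic velocity and the normalized current are
$$j=\sum_zz\,r_{0,z},\qquad v=\chi^{-1}\langle\!\langle j,u_0\rangle\!\rangle,\qquad w=j-\langle j\rangle-vu_0\in\mathcal C_0^d .$$

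### 1.2 Conditions on the jump rates

We assume one of the following.

**(Z) Zero range.** Here $r_{x,z}=p(z)g(\eta_x)$, where $p$ is a finitely supported probability whose support generates the group $\mathbb Z^d$. We require $g(0)=0<g(n)$ for $n\ge1$, and $\sup_n|g(n+1)-g(n)|<\infty$. The marginal is
$$\nu(n)\propto\frac{\alpha^n}{g(1)\cdots g(n)},\qquad 0<\alpha<\liminf_{n\to\infty}g(n).$$

**(X) Exclusion with speed change.** Here $E=\{0,1\}$, and $r_{0,z}\ge0$ is a local function vanishing unless $\eta_0=1$, $\eta_z=0$. The Bernoulli measure $\mu$ of density $\rho\in(0,1)$ is stationary. The group $\mathbb Z^d$ is generated by those $z$ for which
$$r_{0,z}(\eta)+r_{z,-z}(\eta^{0,z})>0\quad\text{whenever }\eta_0=1,\ \eta_z=0 .$$

Totally asymmetric jumps are allowed in both cases. We use two standard facts about the semigroup $P_t$; see [Lig] for (X) and [And, Set] for (Z).

**(F1)** $\mathcal C$ is a core for $L$ in $L^2(\mu)$.

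**(F2)** If $f$ is local and Lipschitz, adding a particle at $x$ changes $P_tf$ by at most $C_fe^{Ct-|x|}$.

In case (Z), both follow from Andjel's theorem that $P_t$ preserves the Lipschitz functions for the metric $\sum_xe^{-|x|}|\eta_x-\eta'_x|$, enlarging their constants by at most $e^{Ct}$. These functions therefore form a core, and each is the limit in graph norm of the local functions $f(\eta\mathbf 1_\Lambda)$.

The adjoint $L^*$ generates the time-reversed process, which is of the same class. In case (Z) its jump law is $p(-z)$. In case (X) its rates are $r_{x+z,-z}(\eta^{x,x+z})$. Write
$$L=-S+A,\qquad S=-\tfrac12(L+L^*),\qquad A=\tfrac12(L-L^*).$$
Then $-S$ is again a generator of the same class, so (F1) applies to it. Stationarity and conservation of particles give $L\mathcal C,\ L^*\mathcal C\subset\mathcal C_0$.

### 1.3 The CLT

Define the two-point function and the bulk diffusivity by
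$$\Gamma(x,t)=\mathbf E\big[u_x(t)u_0(0)\big],\qquad D(t)=\frac1{2\chi t}\sum_x(x-vt)\otimes(x-vt)\,\Gamma(x,t).$$
For a Schwartz function $\varphi$, the fluctuation field is
$$Y^\varepsilon_t(\varphi)=\varepsilon^{d/2}\sum_x\varphi(\varepsilon x-\varepsilon^{-1}vt)\,u_x(\varepsilon^{-2}t).$$

**Theorem 1 (Main theorem).** *Let $d\ge3$ and assume (Z) or (X).*

*(i) As $t\to\infty$, $D(t)$ converges to a finite, strictly positive definite matrix $D$.*

*(ii) As $\varepsilon\to0$, $Y^\varepsilon$ converges in law, in the Skorokhod space of $\mathcal S'(\mathbb R^d)$-valued paths on any interval $[0,T]$, to the stationary solution of*
$$\partial_tY=\nabla\cdot D\nabla Y+\nabla\cdot\sqrt{2\chi D}\,\dot{\mathcal W}.$$
*Here $\dot{\mathcal W}$ is $\mathbb R^d$-valued space-time white noise, and $Y_0$ is white noise of variance $\chi$.*

*(iii) In case (Z), with $m=\sum_zzp(z)$,*
$$\chi D=\frac\alpha2\sum_zp(z)\,z\otimes z+\kappa\,m\otimes m,$$
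*where $0\le\kappa<\infty$, and $\kappa=0$ if and only if $g$ is linear.*

**Remark.** The product form of $\mu$ is used throughout. Driven systems whose stationary measure is not a product are not covered.

### 1.4 Examples

*Zero range.* If $\lim g(n)$ exists in $(0,\infty]$, then (Z) covers every positive density below the critical one. This includes $g(n)=\mathbf 1_{n\ge1}$, the rates $g(n)=n^\gamma$ with $0<\gamma<1$, and the non-attractive condensing rates $g(n)=1+b/n$, $n\ge1$.

*Speed change.* For unit vectors $z$, let $p(z)+p(-z)>0$, $\beta>-1/2$, and
$$r_{0,z}=p(z)\,\eta_0(1-\eta_z)\,(1+\beta\eta_{-z}+\beta\eta_{2z}).$$
The translates of $(\eta_0-\eta_z)(1+\beta\eta_{-z}+\beta\eta_{2z})$ telescope, so Bernoulli measures are stationary and (X) holds. The case $\beta=0$ is simple exclusion.

### 1.5 Related earlier works

For simple exclusion in $d\ge3$, the incompressible limit is due to Esposito, Marra and Yau [EMY]. The fluctuation-dissipation equation is due to Landim and Yau [LY], and the Ornstein–Uhlenbeck limit to Chang, Landim and Olla [CLO]. Related results hold for multi-velocity exclusion with collisions [BEM] and for the stochastic Burgers equation with Gaussian stationary measure [CGT].

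For speed-change lattice gases with Bernoulli stationary measure, Quastel and Valkó [QV] proved upper and lower bounds on the Laplace transform of the diffusivity. For asymmetric zero range, [BKL] obtained diffusive behaviour for profiles that are constant along the drift. The dimension restriction is necessary: see [Mou] for the superdiffusive limit of planar exclusion.

The passage from correctors to fluctuation fields follows [Var, CLO]. Commutators with functions of the degree were used in [LY, SVY]. The relaxed sector condition was introduced in [HTV], where it was verified by degree cutoffs for graded $S$. It was applied to random walks in [KT, T].

### 1.6 Outline of the proof and of the paper

Section 2 writes $S$ and $A$ in terms of one-site difference operators. Section 3 proves that cutting off the Hoeffding degree is uniformly bounded in the Dirichlet norm and has a uniformly bounded commutator with $A$. It also proves that the truncated $A$ obeys a sector bound. Section 4 runs the weak-limit argument of [T], constructs correctors, and proves Theorem 1. The truncation in [T] acts on the size of the coefficients, while ours acts on the degree. No result of [T] is used without proof.

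## 2 Spaces and operators

### 2.1 One-site operators

Let $\pi_x$ denote integration over $\eta_x$. Put
$$a_xf=\begin{cases}f(\eta+\mathbf 1_x)-f(\eta)&\text{in case (Z)},\\ f|_{\eta_x=1}-f|_{\eta_x=0}&\text{in case (X)},\end{cases}\qquad b_x=\pi_xa_x,\qquad c_x=(1-\pi_x)a_x .$$
Then $a_x\pi_x=0$ and $a_xu_x=1$, and operators at different sites commute. In case (X), $c_x=0$ and $a_x^2=0$. In both cases
$$\|b_xf\|\le C\|(1-\pi_x)f\|\le C'\|a_xf\|.\tag{1}$$

This is trivial for (X). For (Z), the first bound follows from
$$\pi_x\big(g(\eta_x)f\big)=\alpha\,\pi_xf(\cdot+\mathbf 1_x).\tag{2}$$
For the second, note that $\nu(l)\le C\vartheta^{l-n}\nu(n)$ for all $l\ge n$ and some $\vartheta<1$. For a function of one variable, Cauchy–Schwarz gives
$$(f(l)-f(0))^2\le C\sum_{n<l}\vartheta^{(n-l)/2}(f(n+1)-f(n))^2,$$
and we sum this against $\nu(l)$.

The orthogonal Hoeffding decomposition is $f=\sum_If_I$, over finite sets $I\subset\mathbb Z^d$, with
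$$f_I=\prod_{x\in I}(1-\pi_x)\prod_{x\notin I}\pi_x\,f .$$
The degree operator $N=\sum_x(1-\pi_x)$ multiplies $f_I$ by $|I|$. We have
$$(a_xf)_J=\begin{cases}c_xf_J,&x\in J,\\ b_xf_{J\cup\{x\}},&x\notin J.\end{cases}\tag{3}$$
Hence, for any sequence $\theta$, with $\theta'(n)=\theta(n+1)-\theta(n)$,
$$a_x\theta(N)=\theta(N+1)a_x-\theta'(N)c_x .\tag{4}$$

Below, $e$ ranges over the coordinate unit vectors. Set $a_{x,e}=a_{x+e}-a_x$. Let $\nabla_{x,e}=a_{x,e}$ in case (Z), and $\nabla_{x,e}=\pi_x\pi_{x+e}a_{x,e}$ in case (X). We use three seminorms:
$$\|f\|_+^2=\langle f,Sf\rangle,\qquad \|f\|_\circ^2=\sum_{x,e}\|\nabla_{x,e}f\|^2,\qquad \|f\|_*^2=\sum_{x,e}\|a_{x,e}f\|^2 .$$
In case (Z) the last two coincide. In case (X), $\nabla_{x,e}$ lowers the degree by exactly one, so different degrees are orthogonal for $\|\cdot\|_\circ$.

### 2.2 The infinitesimal generator

**Lemma 2 (Structure of $S$ and $A$).** *On $\mathcal C$ we have $\|f\|_+\asymp\|f\|_\circ$. Moreover $A=A^0+A'$, where*
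$$\langle f,A^0h\rangle=\sum_{x,z}q(z)\langle a_xf,a_{x+z}h\rangle$$
*with $q$ odd and finitely supported. In case (Z), $A'=0$. In case (X), $A'$ changes the degree by at most some constant $R$, and $|\langle f,A'h\rangle|\le C\|f\|_*\|h\|_*$.*

*Proof.* (Z) By (2) and the identity $\sum_x(a_{x+z}-a_x)h=0$,
$$\langle f,Lh\rangle=\alpha\sum_{x,z}p(z)\langle a_xf,(a_{x+z}-a_x)h\rangle .$$
Thus $q(z)=\frac\alpha2(p(z)-p(-z))$ and $\|f\|_+^2=\frac\alpha2\sum_{x,z}p(z)\|(a_{x+z}-a_x)f\|^2$. Telescoping along paths gives the equivalence of norms.

(X) Let $\sigma_{x,y}$ be the unitary operator exchanging $\eta_x$ and $\eta_y$. A transposition of bounded range is a product of boundedly many transpositions along any generating set of steps. So ellipticity gives $\|f\|_+^2\asymp\sum_{x,e}\|\sigma_{x,x+e}f-f\|^2$. Since $f$ is affine in each variable,
$$\sigma_{x,x+e}f-f=(u_x-u_{x+e})\nabla_{x,e}f,\qquad a_{x,e}f=\nabla_{x,e}f+(u_x-u_{x+e})a_xa_{x+e}f .\tag{5}$$
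The first identity proves the equivalence.

Write $a_I=\prod_{x\in I}a_x$ and $u_I=\prod_{x\in I}u_x$. The operators $1,a_x,a_x^*,a_x^*a_x$ span all operators at site $x$, and each term of $L$ kills constants. Therefore
$$\langle f,Lh\rangle=\sum_{I,\ J\ne\emptyset}\ell(I,J)\langle a_If,a_Jh\rangle,$$
with $\ell$ translation invariant and of finite range. As $\langle a_Iu_J\rangle=\mathbf 1_{I=J}$,
$$\ell(\emptyset,J)=\langle Lu_J\rangle,\qquad \ell(I,\{y\})=\langle L^*u_I,u_y\rangle,\qquad \ell(\{y\},J)=\langle u_y,Lu_J\rangle .$$
Since $L\mathcal C,L^*\mathcal C\subset\mathcal C_0$, the first coefficient vanishes and the other two sum to zero over $y$.

The coefficients of $A$ are $\frac12(\ell(I,J)-\ell(J,I))$. Let $A^0$ collect the terms with $|I|=|J|=1$, and let $A'$ collect the rest. If $y,y'\in I$ are distinct, then $a_y^2=0$ gives
$$\|a_If\|\le C_I\|(a_{y'}-a_y)f\| .$$
If $|I|\ge2$ and $J=\{y\}$, the vanishing sum over $y$ lets us replace $a_yh$ by $(a_y-a_{y_0})h$, with $y_0\in I$. The symmetric case is the same. So every term of $A'$ contains a bounded-range difference of the $a$'s on each side, and Cauchy–Schwarz concludes the proof. ∎

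Put $d_x=\sum_zq(z)a_{x+z}$. Since $q$ is odd,
$$\langle f,A^0h\rangle=\sum_x\langle a_xf,d_xh\rangle=-\sum_x\langle d_xf,a_xh\rangle,\qquad\sum_x\|d_xh\|^2\le C\|h\|_*^2 .\tag{6}$$

### 2.3 The space $\mathcal H_+$

For $f,h\in\mathcal C$ let
$$[f,h]_+=\langle\!\langle f,Sh\rangle\!\rangle,\qquad [f]_+^2=[f,f]_+,\qquad [f]_-=\sup\{\langle\!\langle f,h\rangle\!\rangle:h\in\mathcal C,\ [h]_+\le1\}.$$
Let $\mathcal H_+$ be the Hilbert space obtained from $(\mathcal C,[\cdot]_+)$ by factoring out null vectors and completing. Constants and $u_0$ are null vectors.

Put $f^\Lambda=|\Lambda|^{-1/2}\sum_{x\in\Lambda}\tau_x(f-\langle f\rangle)$. Along growing cubes, $\langle f^\Lambda,h^\Lambda\rangle\to\langle\!\langle f,h\rangle\!\rangle$. So an inequality on $\mathcal C$ between translation-invariant local forms implies the corresponding inequality for $\langle\!\langle\cdot,\cdot\rangle\!\rangle$. We call this *averaging*. For instance, Lemma 2 gives
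$$[f]_+^2\asymp\sum_e\Big\|\sum_x\tau_{-x}\nabla_{x,e}f\Big\|^2 .\tag{7}$$

## 3 Diffusive bounds

### 3.1 Transience and truncation

For a finitely supported function $\Phi$ on $\mathbb Z^d$ with values in a Hilbert space,
$$\|\Phi(y)\|^2\le C\sum_{x,e}\|\Phi(x+e)-\Phi(x)\|^2 .\tag{8}$$
This follows from Fourier inversion, since $|k|^{-2}$ is locally integrable in $d\ge3$. It remains true, with a uniform constant, on the lattice with one site removed. To see this, copy a neighbour's value to that site and reroute its edges.

**Lemma 3 (Consequences of transience).** *Let $f\in\mathcal C$.*

*(i) For any sequence $\theta$, $\ \sum_y\|\theta(N)c_yf\|^2\le C\sup_n\big(n\theta(n)^2\big)\|f\|_*^2$.*

*(ii) If $f$ has degree at most $K$, where $K\ge1$, then $\|f\|_*^2\le CK\|f\|_+^2$.*

*Proof.* (i) Apply (8) to $\Phi(x)=(1-\pi_y)\theta(N)a_xf$, whose value at $y$ is $\theta(N)c_yf$. Then sum over $y$, using $\sum_y\|(1-\pi_y)F\|^2=\langle F,NF\rangle$.

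(ii) Only (X) needs proof. By (5) it suffices to bound $\sum_{y,e}\|a_ya_{y+e}f\|^2$. Fix $y$ and let $\Phi(x)=\|a_ya_xf\|$ for $x\ne y$. For an edge $\{x,x'\}$ avoiding $y$ we have $\Phi(x')=\|a_ya_x\sigma_{x,x'}f\|$. Hence
$$|\Phi(x')-\Phi(x)|\le C\|a_y(\sigma_{x,x'}f-f)\| .$$
Apply (8) on $\mathbb Z^d\setminus\{y\}$ and sum over $y$. Finally use $\sum_y\|a_yF\|^2\le\chi^{-1}K\|F\|^2$, valid for $F$ of degree at most $K$. ∎

For integers $K\ge1$, let $\theta_K$ equal $1$ on $[0,K]$, equal $0$ on $[2K,\infty)$, and be linear in between. Our truncation is $\Theta_K=\theta_K(N)$.

**Lemma 4 (Uniform bounds for the truncation).** *For $f,h\in\mathcal C$, with $C$ independent of $K$,*
$$\|\Theta_Kf\|_+\le C\|f\|_+,\qquad|\langle\Theta_Kf,Ah\rangle-\langle f,A\Theta_Kh\rangle|\le C\|f\|_+\|h\|_+ .$$

*Proof.* (Z) By Lemma 3(i),
$$\sum_x\|\theta_K'(N)c_xf\|^2\le CK^{-1}\|f\|_*^2 .$$
By (4),
$$a_{x,e}\Theta_Kf=\theta_K(N+1)a_{x,e}f-\theta_K'(N)(c_{x+e}-c_x)f,$$
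which gives the first bound. In the commutator the terms containing $\theta_K(N+1)$ cancel, leaving
$$-\sum_x\big(\langle\theta_K'(N)c_xf,d_xh\rangle+\langle d_xf,\theta_K'(N)c_xh\rangle\big).$$
Now use (6).

(X) The first bound holds because different degrees are orthogonal for $\|\cdot\|_\circ$. The operator $A^0$ commutes with $N$. Writing $f^{(n)}$ for the part of degree $n$, the commutator is therefore
$$\sum_{n,n'}(\theta_K(n)-\theta_K(n'))\langle f^{(n)},A'h^{(n')}\rangle .$$
A nonzero term has $|n-n'|\le R$ and $n,n'\le2K+R$. By Lemmas 2 and 3(ii) it is at most
$$C\frac RK(2K+R)\|f^{(n)}\|_\circ\|h^{(n')}\|_\circ$$
in absolute value. Sum by Cauchy–Schwarz. ∎

### 3.2 Bounded degree

**Lemma 5 (Sector bound and $\mathcal H_-$-bound).**

*(i) If $f,h\in\mathcal C$ have degree at most $K$, then $|\langle\!\langle f,Ah\rangle\!\rangle|\le C_K[f]_+[h]_+$.*

*(ii) If $\zeta\in\mathcal C_0$, then $\sum_x\langle\tau_x\zeta,h\rangle^2\le C_\zeta\|h\|_+^2$ for all $h\in\mathcal C$. In particular $[\zeta]_-<\infty$.*

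*Proof.* We first split off the part of $f$ that is affine in each variable. The operator $\mathcal P_x=\pi_x+u_xb_x$ is a bounded projection onto the functions affine in $\eta_x$, and it preserves each Hoeffding subspace. It satisfies $\pi_x(1-\mathcal P_x)=0$ and $a_x(1-\mathcal P_x)=c_x$. So (1) gives $\|(1-\mathcal P_x)f\|\le C\|c_xf\|$.

Put $\bar f=\prod_x\mathcal P_xf$ and $\tilde f=f-\bar f$, and let $f$ have degree at most $K$. Telescoping the product on each $f_I$ gives $\|\tilde f\|^2\le C_K\sum_x\|c_xf\|^2$. Also $c_x\tilde f=c_xf$, and $\sum_x\|b_x\tilde f\|^2\le CK\|\tilde f\|^2$ by (1). With Lemma 3 we obtain
$$\|\tilde f\|^2+\sum_x\|a_x\tilde f\|^2+\|\bar f\|_*^2\le C_K\|f\|_+^2 .\tag{9}$$

Write $\bar f=\sum_I\hat f(I)u_I$, where $u_I=\prod_{x\in I}u_x$. Regard $\hat f$ on $n$-sets as a symmetric function $\hat f_n$ on $(\mathbb Z^d)^n$ which vanishes when two arguments coincide. Let $T_z^i$ shift the $i$-th argument by $z$. Orthogonality of the $u_I$ gives the exact formulas
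$$\|\bar f\|_*^2=\sum_n\frac{\chi^{n-1}}{n!}\sum_{i,e}\|(T_e^i-1)\hat f_n\|_{\ell^2}^2,\qquad\langle\bar f,A^0\bar h\rangle=\sum_n\frac{\chi^{n-1}}{n!}\sum_{i,z}q(z)(\hat f_n,T_z^i\hat h_n)_{\ell^2}.\tag{10}$$

(i) We compare the shifts of single arguments with the shift of all arguments:
$$\prod_iT_z^i-1-\sum_i(T_z^i-1)=\sum_{i<l}(T_z^i-1)(T_z^l-1)\prod_{i'<i}T_z^{i'} .$$
In each term on the right, move one difference onto $\hat f_n$. Since $\sum_z q(z)=0$, (10) yields
$$\Big|\langle\bar f,A^0\bar h\rangle-\chi^{-1}\sum_zq(z)\langle\bar f,\tau_{-z}\bar h\rangle\Big|\le C_K\|\b f\|_*\|\bar h\|_* .$$
The terms of $\langle f,A^0h\rangle$ containing $\tilde f$ or $\tilde h$ are controlled by (6) and (9). The operator $A'$ is controlled by Lemmas 2 and 3(ii). Thus
$$\Big|\langle f,Ah\rangle-\chi^{-1}\sum_zq(z)\langle\bar f,\tau_{-z}\bar h\rangle\Big|\le C_K\|f\|_+\|h\|_+ .$$
After averaging, the subtracted term is $\chi^{-1}\langle\!\langle\bar f,\bar h\rangle\!\rangle\sum_zq(z)=0$.

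(ii) Take $K$ at least the degree of $\zeta$. By Lemma 4 we may replace $h$ by $\Theta_Kh$, so (9) applies to $h$. Distant translates of $\zeta$ are orthogonal, so $\sum_x\langle\tau_x\zeta,\tilde h\rangle^2\le C_\zeta\|\tilde h\|^2$.

It remains to treat the finite sum $\langle\tau_x\zeta,\bar h\rangle=\sum_{I\ne\emptyset}\langle\zeta,u_I\rangle\hat h(I+x)$. For $|I|=n\ge2$, apply (8) in the first argument and sum over $x$:
$$\sum_x\hat h(I+x)^2\le C\sum_e\|(T_e^1-1)\hat h_n\|_{\ell^2}^2 .$$
For $|I|=1$ the coefficients sum to zero, so only differences of $\hat h_1$ occur. Now (9) and (10) prove the bound, and averaging gives $[\zeta]_-<\infty$. ∎

### 3.3 Slowly varying sums and their time integrals

For centred $f\in\mathcal C$ and $0<\varepsilon\le1$, write
$$Y[f,\varphi]=\varepsilon^{d/2}\sum_x\varphi(\varepsilon x)\tau_xf .$$
For Schwartz $\varphi$, this series converges in every $L^p(\mu)$, $p<\infty$, and so does the series for $LY[f,\varphi]$. Identities for local functions, such as Dynkin's formula, extend to these sums. All constants $C_\varphi$ below are uniform over translates of $\varphi$.

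**Lemma 6 (Localization).** *Let $\zeta\in\mathcal C$ be orthogonal to constants and to every $u_y$. Then, for $h\in\mathcal C$,*
$$|\langle Y[\zeta,\varphi],h\rangle|\le C_\varphi\big([\zeta]_-+C_\zeta\varepsilon\big)\big(\|h\|_++\varepsilon\|h\|\big).$$

*Proof.* Give each nonempty finite set $I$ the position $X(I)\in\mathbb R^d$ with coordinates
$$X_i(I)=\log\sum_{y\in I}e^{y_i}.$$
Then $X(I+x)=X(I)+x$. Let $h^\varphi=\sum_{I\ne\emptyset}\varphi(\varepsilon X(I))h_I$. We have
$$\langle\!\langle\zeta,h^\varphi\rangle\!\rangle=\sum_I\sum_x\varphi(\varepsilon x+\varepsilon X(I))\langle\tau_x\zeta_I,h\rangle .$$
Each of the finitely many nonzero $\zeta_I$ belongs to $\mathcal C_0$. So Lemma 5(ii) gives
$$|\langle Y[\zeta,\varphi],h\rangle-\varepsilon^{d/2}\langle\!\langle\zeta,h^\varphi\rangle\!\rangle|\le C_\varphi C_\zeta\,\varepsilon\|h\|_+ .$$
It is therefore enough to prove
$$\varepsilon^{d/2}[h^\varphi]_+\le C_\varphi(\|h\|_++\varepsilon\|h\|).\tag{11}$$

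By (3), $(a_xh^\varphi)_J=\varphi(\varepsilon X(J\cup\{x\}))(a_xh)_J$. Fix $e$ and a finite set $J$. In case (X), only sets $J$ avoiding $0$ and $e$ contribute to (7).

Suppose $\{0,e\}=\{y,y'\}$ with $y\notin J$. Put $I=J\cup\{y\}$ and $I'=J\cup\{y'\}$. Then
$$(\nabla_{x,e}h^\varphi)_{J+x}=\varphi(\varepsilon x+\varepsilon X(I'))\,(\nabla_{x,e}h)_{J+x}\pm\big(\varphi(\varepsilon x+\varepsilon X(I))-\varphi(\varepsilon x+\varepsilon X(I'))\big)\,b_{x+y}h_{I+x}.$$
If instead $0,e\in J$, the formula holds with $I'=J$ and without the second term.

The sums defining $X_i(I)$ and $X_i(I')$ are comparable and differ by at most $Ce^{y_i}$. Hence
$$|X(I)-X(I')|\le C\omega(I,y),\qquad\text{where }\ \omega(I,y)=\sum_ie^{y_i-X_i(I)} .$$
Cauchy–Schwarz in $x$ and (1) now give
$$\varepsilon^d\Big\|\sum_x\tau_{-x}(\nabla_{x,e}h^\varphi)_{J+x}\Big\|^2\le C_\varphi\sum_x\Big(\|(\nabla_{x,e}h)_{J+x}\|^2+\varepsilon^2\omega(I+x,y+x)^2\|h_{I+x}\|^2\Big).$$
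Sum over $J$ and $e$. Each pair consisting of a set and one of its points occurs at most $2d$ times, and $\sum_{y\in I}\omega(I,y)^2\le d^2$ for every $I$. With (7), this proves (11). ∎

The next lemma is a version of the standard forward-backward martingale bound; see [KLO].

**Lemma 7 (Time integrals).** *Let $s\mapsto F_s\in L^2(\mu)$ be continuous, with $|\langle F_s,h\rangle|\le\beta(\|h\|_++\varepsilon\|h\|)$ for all $s$ and all $h\in\mathcal C$. Then*
$$\mathbf E\sup_{t'\le t}\Big(\int_0^{t'}F_s(\eta(s))\,ds\Big)^2\le C\beta^2t(1+\varepsilon^2t).$$

*Proof.* By (F1), $(\varepsilon^2+S)\mathcal C$ is dense in $L^2(\mu)$. At the cost of an arbitrarily small increase of $\beta$, we may thus assume $F_s=(\varepsilon^2+S)G_s$, with $G_s\in\mathcal C$ piecewise constant in $s$. Taking $h=G_s$ gives $\varepsilon^2\|G_s\|^2+\|G_s\|_+^2\le2\beta^2$.

The term $\varepsilon^2G_s$ contributes at most $2\beta^2\varepsilon^2t^2$. Next, add Dynkin's formulas for the process and for its time reversal. The boundary terms cancel, so $2\int SG_s\,ds$ is the sum of a forward and a backward martingale increment. Each martingale has variance at most $4\beta^2t$. Apply Doob's inequality. ∎

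## 4 Proof of Theorem 1

### 4.1 Skew-self-adjointness and correctors

For $f\in\mathcal C$ we have $Af\in\mathcal C_0$. By Lemma 5(ii) there is a unique $Bf\in\mathcal H_+$ with
$$[h,Bf]_+=\langle\!\langle h,Af\rangle\!\rangle,\qquad h\in\mathcal C .$$
By antisymmetry, $B$ vanishes on null vectors. So $B$ is a densely defined skew-symmetric operator on $\mathcal H_+$. It is the operator $S^{-1/2}AS^{-1/2}$, transported to $\mathcal H_+$.

**Proposition 8 (Relaxed sector condition).** *The operator $B$ is essentially skew-self-adjoint on $\mathcal C$.*

*Proof.* By Lemma 4 and averaging, the $\Theta_K$ are uniformly bounded on $\mathcal H_+$. By Lemma 5(i), the formula
$$[h,B_Kf]_+=\langle\!\langle\Theta_Kh,A\Theta_Kf\rangle\!\rangle$$
defines bounded skew-self-adjoint operators $B_K$. For $f\in\mathcal C$ we have $B_Kf=Bf$ once $K$ exceeds the degrees of $f$ and $Af$.

We claim that for every $\xi\in\operatorname{Dom}(B^*)$,
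$$B^*\xi=-\operatorname*{w-lim}_{K\to\infty}B_K\xi .\tag{12}$$
For $f\in\mathcal C$ and large $K$,
$$[B_K\xi,f]_+=-[\xi,Bf]_+=-[B^*\xi,f]_+ .$$
This is convergence against a dense set, so (12) follows once $B_K\xi$ is shown to be bounded.

The averaged commutator estimate of Lemma 4, extended by continuity in the first argument, gives
$$\big|[\xi,B_Kf]_+-[\xi,B\Theta_K^2f]_+\big|\le C[\xi]_+[f]_+,\qquad f\in\mathcal C .$$
Moreover $|[\xi,B\Theta_K^2f]_+|=|[B^*\xi,\Theta_K^2f]_+|\le C[B^*\xi]_+[f]_+$. Hence
$$\sup_K[B_K\xi]_+\le C([\xi]_++[B^*\xi]_+),$$
which proves (12).

For $\xi,\xi'\in\operatorname{Dom}(B^*)$ we now get
$$[B^*\xi,\xi']_+=-\lim_K[B_K\xi,\xi']_+=\lim_K[\xi,B_K\xi']_+=-[\xi,B^*\xi']_+ .$$
So $B^*$ is skew-symmetric, and $\overline B=-B^*$. ∎

**Proposition 9 (Correctors).** *For every $\zeta\in\mathcal C_0$ there are $f^n\in\mathcal C_0$ which converge in $\mathcal H_+$ and satisfy $[\zeta+Lf^n]_-\to0$. Their limit vanishes only if $\langle\!\langle\zeta,\zeta\rangle\!\rangle=0$.*

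*Proof.* By Lemma 5(ii), some $\zeta^\sharp\in\mathcal H_+$ represents the functional $\langle\!\langle\cdot,\zeta\rangle\!\rangle$. By Proposition 8, $I-\overline B$ is invertible. Put $\xi=(I-\overline B)^{-1}\zeta^\sharp$, and choose $f^n\in\mathcal C$ converging to $\xi$ in the graph norm. Subtracting null vectors, we arrange $f^n\in\mathcal C_0$. Then
$$[\zeta+Lf^n]_-=[\zeta^\sharp-(I-B)f^n]_+\to0 .$$
If $\xi=0$ then $\zeta^\sharp=0$, and so $\langle\!\langle\zeta,\zeta\rangle\!\rangle=0$. ∎

Apply this to the components of $w$, and denote the resulting sequence by $f^n\in\mathcal C_0^d$. Let
$$\Delta_zf(\eta)=\sum_x\big(\tau_xf(\eta^{0,z})-\tau_xf(\eta)\big).$$
For $f\in\mathcal C_0^d$ define
$$D_f=\frac1{2\chi}\sum_z\big\langle r_{0,z}\,(z+\Delta_zf)\otimes(z+\Delta_zf)\big\rangle .\tag{13}$$
Since $[f_i]_+^2=\frac12\sum_z\langle r_{0,z}(\Delta_zf_i)^2\rangle$, the limit $D:=\lim_nD_{f^n}$ exists and is finite.

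### 4.2 Martingale approximation

Fix $f\in\mathcal C_0^d$. In microscopic time $s$, set $\varphi_s=\varphi(\cdot-\varepsilon sv)$ and
$$F_s=Y[u_0,\varphi_s]+\varepsilon\sum_iY[f_i,\partial_i\varphi_s].$$
Below, $O(\varepsilon^k)$ denotes a term whose $L^2(\mu)$ norm is at most $C_\varphi C_f\varepsilon^k$, uniformly in $s$.

**The drift.** Decompose
$$w_i+Lf_i=\zeta_i+\sum_y\lambda_{i,y}u_y,$$
with $\zeta_i$ orthogonal to every $u_y$. The left side is in $\mathcal C_0$, so $\sum_y\lambda_{i,y}=0$ and $[\zeta_i]_-=[w_i+Lf_i]_-$. We Taylor expand
$$LY[u_0,\varphi]=\varepsilon^{d/2}\sum_{x,z}(r_{x,z}-\langle r_{0,z}\rangle)\big(\varphi(\varepsilon x+\varepsilon z)-\varphi(\varepsilon x)\big).$$

The first-order term is $\varepsilon\sum_iY[v_iu_0+w_i,\partial_i\varphi]$. Its $v$-part cancels $\partial_sY[u_0,\varphi_s]$, and $w_i$ combines with $Lf_i$. Summation by parts turns the contribution of $\sum_y\lambda_{i,y}u_y$ into a term of order $\varepsilon^2$. We split every local function appearing at order $\varepsilon^2$ into a multiple of $u_0$ and an element of $\mathcal C_0$. This gives
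$$(\partial_s+L)F_s=\varepsilon^2Y[u_0,\widetilde D_f:\nabla^2\varphi_s]+\varepsilon\sum_iY[\zeta_i,\partial_i\varphi_s]+\varepsilon^2\sum_{i,l}Y[k_{il},\partial_i\partial_l\varphi_s]+O(\varepsilon^3).\tag{14}$$
Here $\widetilde D_f$ is a constant symmetric matrix and $k_{il}\in\mathcal C_0$. Both depend on $f$, but not on $\varepsilon$ or $\varphi$.

**The martingale.** Let
$$M_t=F_t(\eta(t))-F_0(\eta(0))-\int_0^t\big((\partial_s+L)F_s\big)(\eta(s))\,ds .$$
A jump from $x$ to $x+z$ changes $F_s$ by
$$\varepsilon^{1+d/2}\,\nabla\varphi_s(\varepsilon x)\cdot(z+\tau_x\Delta_zf),$$
up to a term of one higher order in $\varepsilon$ that decays rapidly in $\varepsilon x-\varepsilon sv$. By finite-range dependence under $\mu$, the rate of the predictable bracket is
$$\sum_{x,z}r_{x,z}\big(F_s(\eta^{x,x+z})-F_s(\eta)\big)^2=2\chi\varepsilon^2\int\nabla\varphi\cdot D_f\nabla\varphi+O(\varepsilon^3).\tag{15}$$
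The mean of the left side is $2\|F_s\|_+^2$. With fourth powers in place of squares, the mean is $O(\varepsilon^{d+4})$.

**Identification of the matrix.** We have
$$\langle F_s,(\partial_s+L)F_s\rangle=\tfrac12\partial_s\|F_s\|^2-\|F_s\|_+^2 .$$
The derivative on the right is $o(\varepsilon^2)$, because it is a finite sum of Riemann sums of Schwartz functions with zero integral. Insert (14) and (15), divide by $\varepsilon^2$, and let $\varepsilon\to0$. The matrices $\int\nabla\varphi\otimes\nabla\varphi$ span all symmetric matrices, so
$$\chi(\widetilde D_f-D_f)_{il}=\tfrac12\big(\langle\!\langle f_i,\zeta_l\rangle\!\rangle+\langle\!\langle f_l,\zeta_i\rangle\!\rangle\big).$$
Since $|\langle\!\langle f_i,\zeta_l\rangle\!\rangle|\le[f_i]_+[\zeta_l]_-$, it follows that $\widetilde D_{f^n}\to D$.

**The error.** Define $\mathcal R_t$ by
$$Y_t^\varepsilon(\varphi)=Y_0^\varepsilon(\varphi)+\int_0^tY_s^\varepsilon(D:\nabla^2\varphi)\,ds+M_{\varepsilon^{-2}t}+\mathcal R_t .\tag{16}$$
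We claim that
$$\Big(\mathbf E\sup_{t\le T}\mathcal R_t^2\Big)^{1/2}\le C_{\varphi,T}\Big(|\widetilde D_f-D|+\sum_i[\zeta_i]_-+C_f\varepsilon^{1/2}\Big).\tag{17}$$

Replacing $\widetilde D_f$ by $D$ in the first term of (14) costs $C_{\varphi,T}|\widetilde D_f-D|$. The second term is bounded by Lemmas 6 and 7. The third contributes $O(\varepsilon)$, by Lemmas 5(ii) and 7. The remainder contributes $O(\varepsilon)$ directly.

It remains to bound the boundary terms $\varepsilon H_s$, where $H_s=Y[f_i,\partial_i\varphi_s](\eta(s))$. Both $H_s$ and its drift are normalized sums of centred local functions, so they are bounded in $L^4$. The bracket and the fourth powers of the jumps are estimated as in (15). Dynkin's formula and Burkholder's inequality therefore give $\mathbf E\sup_{n\le s\le n+1}H_s^4\le C_\varphi C_f$. Summing over unit intervals,
$$\mathbf E\sup_{s\le T\varepsilon^{-2}}(\varepsilon H_s)^4\le C_{\varphi,T}C_f\varepsilon^2 .$$
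This proves (17).

### 4.3 Conclusion

**Part (i).** By Lemma 2 and Jensen's inequality, $\|F_0\|_+^2\ge c\sum_{x,e}\langle a_{x,e}F_0\rangle^2$. The corrector contributes to $\langle a_{x,e}F_0\rangle$ only at order $\varepsilon^{2+d/2}$. So (15) gives
$$\chi\int\nabla\varphi\cdot D_f\nabla\varphi\ge c\int|\nabla\varphi|^2$$
for all $f$ and $\varphi$. Hence $D$ is strictly positive definite.

Now fix a microscopic time $t$. By (F2) and (1), $\Gamma(\cdot,t)$ decays exponentially. Conservation of particles gives $\sum_x\Gamma(x,t)=\chi$. Let $U=Y[u_0,\varphi_t](\eta(t))-Y[u_0,\varphi](\eta(0))$. Then
$$\varepsilon^{-2}\mathbf EU^2=\varepsilon^{d-2}\sum_{x,y}\Gamma(x,t)\big(\varphi(\varepsilon(y+x-vt))-\varphi(\varepsilon y)\big)^2\ \xrightarrow[\varepsilon\to0]{}\ 2\chi t\int\nabla\varphi\cdot D(t)\nabla\varphi .$$
On the other hand, (14) and Lemmas 6 and 7 give
$$\limsup_{\varepsilon\to0}\ \varepsilon^{-1}\big(\mathbf E(U-M_t)^2\big)^{1/2}\le C_\varphi\Big(\sqrt t\sum_i[\zeta_i]_-+C_f\Big).$$
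Using (15) for $\mathbf EM_t^2$, we obtain
$$\Big|\Big(\int\nabla\varphi\cdot D(t)\nabla\varphi\Big)^{1/2}-\Big(\int\nabla\varphi\cdot D_f\nabla\varphi\Big)^{1/2}\Big|\le C_\varphi\Big(\sum_i[\zeta_i]_-+C_ft^{-1/2}\Big).$$
Take $f=f^n$, let $t\to\infty$, and then let $n\to\infty$. This gives $D(t)\to D$.

**Part (ii).** Take $f=f^{n(\varepsilon)}$, with $n(\varepsilon)\to\infty$ so slowly that $C_f\varepsilon^{1/2}\to0$ for all the constants above. Then $\mathcal R\to0$ uniformly on $[0,T]$, in $L^2$.

By (15), the bracket of $M_{\varepsilon^{-2}t}$ converges in $L^2$ to $2\chi t\int\nabla\varphi\cdot D\nabla\varphi$. The expected sum of the fourth powers of its jumps tends to zero. So these martingales are bounded in $L^4$, and they converge to a Brownian motion by the martingale invariance principle [EK, Theorem 7.1.4].

The integral in (16) is tight, since its increments have second moment at most $C_\varphi|t-s|^2$. Thus $Y^\varepsilon(\varphi)$ is tight for every $\varphi$, with continuous limits. By Mitoma's criterion [Mit], $Y^\varepsilon$ is tight.

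For any limit point, $Y_0$ is white noise of variance $\chi$, by the classical CLT. By (16) and the $L^4$ bound,
$$Y_t(\varphi)-Y_0(\varphi)-\int_0^tY_s(D:\nabla^2\varphi)\,ds$$
is a continuous martingale in the filtration of $Y$, with bracket $2\chi t\int\nabla\varphi\cdot D\nabla\varphi$. Given the initial law, this martingale problem has a unique solution [HS]. It is the process stated in the theorem.

**Part (iii).** In case (Z), (2) gives $v=\alpha m/\chi$ and $w=mw_0$, where $w_0=g(\eta_0)-\alpha-\alpha u_0/\chi$. We may take $f^n=mf_0^n$, with $f_0^n$ the correctors of $w_0$. The cross terms in (13) vanish, since (2) gives
$$\langle g(\eta_0)\Delta_zf\rangle=\alpha\sum_x\langle(a_{x+z}-a_x)f\rangle=0 .$$
So the formula holds with $\kappa=\lim_n[f_0^n]_+^2$. By Proposition 9, $\kappa=0$ exactly when $w_0=0$, that is, when $g$ is linear. ∎

### 4.4 Bonus: the second-class particle

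Assume (Z), with $g$ nondecreasing. Let $Q(t)$ be the position of a second-class particle started at the origin. The other particles start from $\mu$, with the marginal at the origin replaced by
$$\hat\nu(n)=\chi^{-1}\sum_{l>n}(l-\rho)\nu(l).$$

**Proposition 10 (CLT for the second-class particle).** *For $d\ge3$, $t^{-1/2}(Q(t)-vt)$ converges in law, and with its second moments, to the centred Gaussian law with covariance $2D$.*

*Proof.* Summation by parts in $\eta_0$ and the basic coupling give
$$\Gamma(x,t)=\langle u_0,P_t\eta_x\rangle=\chi\,\mathbf P(Q(t)=x),$$
as in [BS]. So the second moments converge by Theorem 1(i).

Put $Z_\varepsilon=\varepsilon(Q(\varepsilon^{-2})-\varepsilon^{-2}v)$ and $\Phi(z)=\int\varphi(y+z)\psi(y)\,dy$, for Schwartz $\varphi,\psi$. Then
$$\mathbf E[Y_1^\varepsilon(\varphi)Y_0^\varepsilon(\psi)]=\chi\,\mathbf E\Phi(Z_\varepsilon)+o(1).$$
The fields are bounded in $L^4$. By Theorem 1(ii), the left side therefore tends to $\chi\,\mathbf E\Phi(Z)$, with $Z$ centred Gaussian of covariance $2D$. Such functions $\Phi$ are dense in $C_0(\mathbb R^d)$, which proves the claim. ∎
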